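\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\newcommand{\myparagraph}[1]{\vspace{.05in}\noindent{\bf #1.}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\win}{\mathrm{win}}
\newcommand{\scan}{\mathrm{scan}}

\title{Parallel Batch-Dynamic Maximal Independent Set\\ with Constant Work per Update}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a maximal independent set (MIS) of an $n$-vertex graph can be maintained with constant expected work per edge update against an oblivious adversary. Our algorithm processes any batch of $b$ insertions and deletions in $O(b)$ expected work, without amortization, and in $O(\log^2 n)$ depth with high probability. The work is optimal. The best previous bounds, due to Blelloch, Brady, Dhulipala, Fineman and Lo (2026), were $O(b\log^2 n\log\Delta)$ work and $O(\log^5 n)$ depth, where $\Delta$ is the maximum degree. The result is new for single updates too, where it gives a sequential dynamic MIS algorithm with $O(1)$ expected update time.

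Like its predecessors, the algorithm maintains the greedy MIS for a random vertex order. The main step is a sharper analysis of how an update spreads through the greedy process. We describe the spread by a branching process on edges and prove that, on every graph, its expected size falls by a factor of $3/4$ every three generations. A second argument shows that the influenced vertices can be found in $O(\log n)$ parallel rounds, with no vertex processed twice.
\end{abstract}

\section{Introduction}

An independent set of a graph is \emph{maximal} (an MIS) if no further vertex can be added to it. The simplest way to find one is to scan the vertices in an order $\pi$ and keep each vertex that has no kept neighbor. The output is the lexicographically first MIS (LFMIS) for $\pi$. When $\pi$ is uniformly random, we call it the R-LFMIS.

In the parallel static setting, randomized algorithms of polylogarithmic depth go back to the 1980s~\cite{Luby,ABI}. Blelloch, Fineman and Shun~\cite{BFS} showed that the R-LFMIS itself can be computed with linear work in $O(\log^2 n)$ rounds with high probability (whp). Fischer and Noever~\cite{FN} reduced the number of rounds to $O(\log n)$.

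In the sequential dynamic setting, Censor-Hillel, Haramaty and Karnin (CHK)~\cite{CHK} proved that an edge update changes the R-LFMIS in only $O(1)$ vertices in expectation. Finding those vertices quickly has proved harder. After a line of work with polynomial update times that began with~\cite{AOSS}, Chechik and Zhang (CZ)~\cite{CZ} and Behnezhad et al.\ (BDHSS)~\cite{BDHSS} obtained $O(\log^4 n)$ expected time against an oblivious adversary. Adaptive adversaries are a different matter: there the best upper bounds are polynomial~\cite{CFZ}, and there is a conditional polynomial lower bound for combinatorial algorithms~\cite{BBFKS}.

In the parallel batch-dynamic setting, many updates arrive together and are to be processed in low depth. Blelloch, Brady, Dhulipala, Fineman and Lo (BBDFL)~\cite{BBDFL} gave the first efficient MIS algorithm in this setting. Their $O(\log^2 n\log\Delta)$ expected work per update is also the best sequential bound that we know of. For maximal matching, by contrast, constant amortized work per update is known both sequentially~\cite{Sol} and in parallel~\cite{BB}. BBDFL ask whether their logarithmic factors can be reduced, and whether the gap between MIS and matching is real. We remove all of the factors.

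\begin{theorem*}[Informal; see Theorem~\ref{thm:main}]
Against an oblivious adversary, the R-LFMIS can be maintained so that every batch of $b$ edge insertions and deletions takes $O(b)$ expected work and $O(\log^2 n)$ depth whp.
\end{theorem*}

\begin{table}[ht]
\centering
\begin{tabular}{l|c|c}
Algorithm & Expected work per update & Depth per batch (whp)\\ \hline
CZ~\cite{CZ} & $O(\log^4 n)$ & sequential\\
BDHSS~\cite{BDHSS} & $O(\log^2 n\log^2\Delta)$ & sequential\\
BBDFL~\cite{BBDFL} & $O(\log^2 n\log\Delta)$ & $O(\log^5 n)$\\
BBDFL~\cite{BBDFL} & $O(\log^3 n\log\Delta)$ & $O(\log^2 n)$\\
This paper & $O(1)$ & $O(\log^2 n)$
\end{tabular}
\caption{Dynamic MIS against an oblivious adversary.}
\end{table}

The work is optimal because the batch has to be read. The depth matches that of the round-by-round static algorithm~\cite{BFS,FN}. The maintained set depends only on the current graph and on $\pi$. The algorithm also keeps the earliest MIS neighbor of every vertex, so it maintains the Pivot correlation clustering~\cite{ACN} exactly. Constant update time was previously known for a pruned version of Pivot~\cite{DMM24}, which does not compute an MIS.

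\section{Technical Overview}

The estimates in this section are heuristic and are not used in the proofs. Think of the greedy scan as running from time $0$ to time $1$.

\myparagraph{Challenge: Every time scale seems to pay}
BBDFL follow a batch through the scan by calling a vertex \emph{undecided} when its presence in the remaining graph may depend on the batch. A vertex that becomes undecided at time $t$ must inspect its remaining neighbors, of which there are $O(\log n/t)$ whp. Even if one could use the typical value $1/t$, the analysis of BBDFL would charge a constant per update to each interval $[t,2t]$, for a total of $\log\Delta$. To reach a constant, we must show that the disturbance dies out as it crosses these intervals.

\myparagraph{Challenge: The obvious branching bound is critical}
Consider an edge from an undecided vertex $x$ to an unaffected vertex $y$ with $d$ unaffected neighbors. If the scan reaches $x$ first, then $y$ becomes undecided and up to $d$ new edges of this kind appear. If it first reaches one of the $d$ neighbors, the edge disappears. So each edge has at most one successor in expectation. This balance is due to Dalirrooyfard, Makarychev and Mitrovi\'c~\cite{DMM24,DMM26}, who apply it to ``dangerous paths'' in order to bound the query complexity of the recursive greedy algorithm~\cite{YYI}. It bounds each generation of edges, but our work is the sum over all generations.

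\myparagraph{Challenge: Parallel propagation repeats work}
If changes are propagated eagerly, a vertex can enter and leave the MIS many times. BBDFL limit this by processing $O(\log^3 n)$ ranges of $\pi$ in turn. The alternative, taken sequentially by CZ, is to find the influence set first and then rerun the greedy algorithm on it. BBDFL point out that the number of parallel rounds needed to find that set is not controlled by the static round bounds, and they leave open whether it is polylogarithmic whp.

\subsection{Our approach}

(1) We use a slight variant of the influence process of BBDFL, and place a \emph{token} on each edge from an undecided vertex to an unaffected one. The expected work will be proportional to $b$ plus the expected number of tokens.

(2) We prove that a token has at most $3/4$ great-grandchildren in expectation (Lemma~\ref{lem:decay}). The loss missing from the balance above is that an undecided vertex can itself be eliminated, which destroys all of its tokens at once. This loss is quadratic in the degree. It can be tiny in any one generation, because degrees may decay quickly. But the degree of $y$ decays quickly only if its neighbors have large degrees, and then the loss appears one generation later. To compare the generations, we show that moving the relevant undecided vertices earlier in the order leaves the rest of the process essentially unchanged.

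(3) We find the influence set by a search that opens each vertex at most once. We prove that the search ends in $O(\log n)$ rounds whp, using the square root of the degree as a potential (Lemma~\ref{lem:chain}). This answers the question above for our version of the influence set. When the batch is empty, the lemma gives a short proof of the upper bound of Fischer and Noever~\cite{FN}. For related work on the depth of the recursive greedy algorithm, see~\cite{MS}.

(4) As in BDHSS and BBDFL, we organize each adjacency list by elimination time. Keeping the lists sorted would be too slow, so we bucket them. With $O(\log^2 n)$ buckets, the rounding costs only a constant factor, and the nonempty buckets can still be located with word operations.

\section{Preliminaries}\label{sec:prelim}

\myparagraph{Parallel model}
We use the binary fork-join model~\cite{BFGS} with words of $\Theta(\log n)$ bits, as in BBDFL. Work counts all operations, and depth is the length of the longest chain of dependent operations. A bound holds whp if, for every constant $c$, it holds with probability at least $1-n^{-c}$, with a hidden constant depending on $c$. We assume $n\ge4$.

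\myparagraph{Parallel primitives}
On $k\le\mathrm{poly}(n)$ items, prefix sums, filtering and flattening take $O(k)$ work and $O(\log n)$ depth. A semisort groups items by key in $O(k)$ expected work and $O(\log n)$ depth whp~\cite{GSSB,BFGS}. We use it to remove duplicates and to combine concurrent updates to one counter, minimum or bag. A \emph{bag} is an unordered collection that supports inserting $k$ items, deleting $k$ items given by pointers, and listing $k$ items, each in $O(k)$ work and $O(\log n)$ depth~\cite{Bag}.

\myparagraph{Batch-dynamic model}
The vertex set $V$ is fixed and the graph starts empty. A batch consists of a set $E_+$ of absent edges to insert and a set $E_-$ of present edges to delete. A deletion comes with a pointer to the record of its edge (see Appendix~\ref{app:hash}). The adversary fixes all batches in advance.

We analyze a single batch. Let $G$ and $G'$ be the graphs before and after it, let $B=E_+\cup E_-$ and $b=|B|\ge1$, and let $H$ consist of the edges common to $G$ and $G'$. Thus $H$ and $B$ are disjoint, and both are independent of $\pi$. We write $N_H(v)$ and $N_B(v)$ for the two kinds of neighbors, and $N(v)=N_H(v)\cup N_B(v)$.

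\myparagraph{LFMIS and eliminators}
Let $\pi(v)\in\{1,\dots,n\}$ be the position of $v$ in the random order. Let $M$ and $M'$ be the LFMIS of $G$ and of $G'$. A vertex is \emph{marked} if it is in $M$. The \emph{eliminator} of $v$ is the earliest marked vertex among $v$ and its neighbors in $G$, and its position $\ell(v)$ is the \emph{elimination time} of $v$. So $\ell(v)\le\pi(v)$, with equality exactly when $v$ is marked. Define $\ell'$ in the same way for $G'$.

\myparagraph{Parallel static MIS}
The parallel greedy algorithm~\cite{BFS} computes the LFMIS in rounds. In each round it selects all remaining vertices that have no earlier remaining neighbor, and removes them and their neighbors. If each vertex counts its earlier remaining neighbors, the total expected work is linear in the size of the graph, and each round has depth $O(\log n)$ whp.

\myparagraph{Continuous time}
In the analysis we generate $\pi$ by sorting independent exponential \emph{ranks} $r(v)$ of mean $1$. We say that $v$ is \emph{picked} at time $r(v)$, which is \emph{step} $\pi(v)$. At any stopping time, the remaining waits of the unpicked vertices are again independent exponentials of mean $1$. Let $R_t$ be the set of vertices not picked before time $t$. Each of them is picked at rate $1$, which gives the standard \emph{rate formula}: if $h(t,v)\ge0$ is determined by the history before time $t$, then
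\begin{equation}\label{eq:rate}
\E\sum_{v} h(r(v),v)=\E\int_0^\infty\sum_{v\in R_t}h(t,v)\,dt .
\end{equation}

\section{Influence Analysis of MIS}\label{sec:influence}

\begin{table}[ht]
\centering
\begin{tabular}{c|l}
Symbol & Meaning\\ \hline
$H$, $B$ & unchanged edges, updated edges\\
$R\supseteq A\supseteq C$ & unpicked, alive and clean vertices\\
$I$, $S$ & vertices that are clean, respectively undecided, when picked\\
$c(v)$ & the step at which $v$ stops being clean\\
$d_i(v)$ & the number of alive $H$-neighbors of $v$ just before step $i$
\end{tabular}
\caption{Notation for the influence process.}
\end{table}

The \emph{influence process} has a state $(R,A,C)$ with $R\supseteq A\supseteq C$, initially $(V,V,V)$. Vertices of $A$ are \emph{alive}, vertices of $C$ are \emph{clean}, and vertices of $A\setminus C$ are \emph{undecided}. When $v$ is picked, it is removed from all three sets, and:
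\begin{itemize}
\item in every case, $N_B(v)$ is removed from $C$;
\item if $v$ was undecided, $N_H(v)$ is removed from $C$;
\item if $v$ was clean, $N_H(v)$ is removed from both $A$ and $C$.
\end{itemize}
This is the process of BBDFL, except that an updated edge takes effect even if its earlier endpoint is no longer alive. A subscript $t$ denotes the value of a set just before time $t$.

Let $I$ be the set of vertices that are clean when picked. The \emph{influence set} $S$ is the set of vertices that are undecided when picked. A vertex is \emph{touched} if it is undecided at some time. Let $c(v)$ be the step at which $v$ leaves $C$, and let $d_i(v)=|N_H(v)\cap A|$ just before step $i$. The goal of this section is the following bound.

\begin{theorem}\label{thm:influence}
$\displaystyle \E\sum_{v\text{ touched}}\bigl(1+d_{c(v)}(v)\bigr)\le 26\,b$.
\end{theorem}

\subsection{Tokens}

A token sits on an ordered pair $(x,y)$ with $xy\in H$, where $x$ is undecided and $y$ is clean. It is \emph{live} from its creation until it \emph{ends}. It ends as soon as $x$ stops being undecided, $y$ stops being clean, or a vertex of $N_B(x)$ is picked. Equivalently, it ends at the first pick of a vertex in
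\[
K(x,y)=(N_H(x)\cap C)\ \cup\ (N_H(y)\cap A)\ \cup\ \bigl((N_B(x)\cup N_B(y))\cap R\bigr).
\]
This set contains $x$ and $y$, and it only shrinks over time. Tokens are created just after a vertex $v$ is picked, by two rules that refer to the state after the pick.
\begin{itemize}
\item For each alive $x\in N_B(v)$ and each clean $y\in N_H(x)$, create a \emph{root} token on $(x,y)$.
\item For each token on a pair $(v,y)$ that was live just before the pick, and each clean $z\in N_H(y)$, create a \emph{child} of that token on $(y,z)$.
\end{itemize}

\begin{lemma}\label{lem:roots}
At all times, each pair $(x,y)$ with $xy\in H$, $x$ undecided and $y$ clean carries exactly one live token. The expected number of roots is at most $2b$.
\end{lemma}
\begin{proof}
We prove the first claim by induction over the picks. A vertex $x$ becomes undecided through the pick of either a $B$-neighbor or an undecided $H$-neighbor $v$. In the first case the root rule supplies the tokens. In the second case $(v,x)$ carried exactly one token, and the child rule supplies them. If $x$ was already undecided and one of its $B$-neighbors is picked, its old tokens end and the root rule replaces them.

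Now fix one of the $2b$ ordered pairs $(v,x)$ with $vx\in B$. By~\eqref{eq:rate}, the expected number of roots that it creates is at most $\E\int \mathbf 1[x\in A_t]\,|N_H(x)\cap C_t|\,dt$. By~\eqref{eq:rate} again, this is the expected number of times that a clean $H$-neighbor of $x$ is picked while $x$ is alive. That happens at most once.
\end{proof}

For a live token on $(x,y)$, let
\[
Z(x,y)=(N_H(y)\cap C)\setminus N(x)\ \subseteq\ K(x,y).
\]
If $x$ is picked next, the token has one child for each vertex of $Z(x,y)$. Call a token \emph{lost} if the pick that ends it lies in $K(x,y)\setminus Z(x,y)$.

Fix a token and condition on the history up to its creation. Let $\mu_j$ be the expected number of its descendants exactly $j$ generations below it, so that $\mu_0=1$. Let $\lambda_j$ be the expected number of those descendants that are lost.

\begin{lemma}\label{lem:balance}
For all $j\ge0$, $\mu_{j+1}=\mu_j-\lambda_j$.
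\end{lemma}
\begin{proof}
Consider any token. By~\eqref{eq:rate}, its expected number of children is the expected integral of $|Z|$ over its life. By~\eqref{eq:rate} again, so is the probability that it is ended by a pick in $Z$. Every token ends, so this is the probability that it is not lost. Sum over generation $j$.
\end{proof}

\subsection{Tokens die out}

We continue with a fixed token on $(x,y)$, and restart the clock at its creation. Let $\tau$ be the time at which it ends. For $t\le\tau$, write $K_t$ and $Z_t$ for its two sets. For $z\in Z_t$, define
\begin{align*}
W_t(z)&=(N_H(z)\cap C_t)\setminus(N(x)\cup N(y)),\\
Y_t(z)&=\bigl((N_H(z)\cap A_t)\cup(N_B(z)\cap R_t)\bigr)\setminus(K_t\cup W_t(z)).
\end{align*}
Since $K_t\subseteq N(x)\cup N(y)$, the sets $K_t$, $W_t(z)$ and $Y_t(z)$ are disjoint. Their union is exactly the set of vertices whose pick would end the token or remove $z$ from $C$. Let
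\[
\kappa_t=|K_t|,\qquad \beta_t=|Z_t|,\qquad \gamma_t(z)=|W_t(z)|,\qquad \eta_t(z)=|Y_t(z)|.
\]

The next lemma compares a run in which the token is still waiting with runs in which it has already had descendants.

\begin{lemma}\label{lem:shift}
Fix $t>0$ and the ranks of all vertices other than $x$ and $y$. Suppose that the token is live at time $t$ when $r(x),r(y)>t$. Call this the reference run, and let all sets with subscript $t$ refer to it. They do not depend on the exact values of $r(x)$ and $r(y)$.
\begin{enumerate}
\item[(a)] If instead $r(x)<t<r(y)$, then the state at time $t$ is
$(R_t\setminus\{x\},\ A_t\setminus\{x\},\ C_t\setminus N(x))$,
and for each $z\in Z_t$ the token has a live child on $(y,z)$.
\item[(b)] If instead $r(x)<r(y)<t$, then the state at time $t$ is
$(R_t\setminus\{x,y\},\ A_t\setminus\{x,y\},\ C_t\setminus(N(x)\cup N(y)))$,
and for each $z\in Z_t$ and $w\in W_t(z)$ the token has a live grandchild on $(z,w)$.
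\end{enumerate}
\end{lemma}
\begin{proof}
We claim that at every time up to $t$, the modified state is obtained from the reference state by deleting from $R$ and $A$ whichever of $x,y$ have been picked, and deleting their neighbors from $C$. We use induction over the picks. When $x$ or $y$ is picked it is undecided, so the pick has exactly this effect. Let $v$ be any other vertex picked before $t$. The token survives in the reference run, so $v\notin K$ when it is picked there. In particular, $v$ is not a clean vertex of $N(x)\cup N(y)$. Hence $v$ has the same status in both runs, and its pick makes the same deletions. This proves the claim, and with it the formulas for the states.

The two runs agree until $r(x)$, so the token is live when $x$ is picked. Let $z\in Z_t$. By the claim, from time $r(x)$ until time $\min(t,r(y))$ the vertex $y$ is undecided and $z$ is clean. No vertex of $N_B(y)$ is picked before $t$, since $y$ stays clean in the reference run and $x\notin N_B(y)$. So a child is created on $(y,z)$ and stays live for this whole interval, which proves (a).

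In case (b), this child is live when $y$ is picked. From then until time $t$, the vertex $z$ is undecided and each $w\in W_t(z)$ is clean. No vertex of $N_B(z)$ is picked before $t$, since $z$ stays clean in the reference run and $x,y\notin N_B(z)$. So the grandchild on $(z,w)$ is created and stays live.
\end{proof}

\begin{lemma}\label{lem:loss}
We have
\[
\lambda_1\ge\E\int_0^\tau t\Bigl(\beta_t^2+\sum_{z\in Z_t}\eta_t(z)\Bigr)dt
\qquad\text{and}\qquad
\lambda_2\ge\E\int_0^\tau\frac{t^2}{2}\sum_{z\in Z_t}\gamma_t(z)^2\,dt .
\]
\end{lemma}
\begin{proof}
Let $D_j(t)$ be the sum of $|K\setminus Z|$ over the generation-$j$ descendants that are live at time $t$. By~\eqref{eq:rate}, $\lambda_j=\int_0^\infty\E D_j(t)\,dt$. Fix $t$ and the ranks of the vertices other than $x,y$. The integrands on the right contribute only if the hypothesis of Lemma~\ref{lem:shift} holds and $r(x),r(y)>t$. Assume that hypothesis. The event $r(x),r(y)>t$ has probability $e^{-2t}$.

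Case (a) of Lemma~\ref{lem:shift} has probability $(1-e^{-t})e^{-t}\ge te^{-2t}$. In that case consider the child on $(y,z)$. Its set $Z$ is $W_t(z)$. Its set $K$ contains the clean $H$-neighbors of $y$, which form the set $Z_t$, and it also contains $Y_t(z)$. The sets $Z_t\subseteq K_t$, $Y_t(z)$ and $W_t(z)$ are disjoint. Therefore $D_1(t)\ge\sum_{z\in Z_t}(\beta_t+\eta_t(z))$.

Case (b) has probability $(1-e^{-t})^2/2\ge(t^2/2)e^{-2t}$. In that case consider the grandchild on $(z,w)$. Its set $K$ contains the clean $H$-neighbors of $z$, which form the set $W_t(z)$, and its set $Z$ avoids $N(z)$. Therefore $D_2(t)\ge\sum_{z\in Z_t}\gamma_t(z)^2$.

Averaging over the other ranks and integrating over $t$ gives both bounds.
\end{proof}

\begin{lemma}\label{lem:decay}
For every token, $\mu_3\le 3/4$.
\end{lemma}
\begin{proof}
For $z\in Z_0$, let $\tau_z$ be the time at which the token ends or $z$ leaves $C$, whichever is first. Then
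\[
\mu_1=\E\int_0^\tau\beta_t\,dt=\sum_{z\in Z_0}\E\tau_z .
\]
The time $\tau_z$ is the time of the first pick in $K_t\cup Y_t(z)\cup W_t(z)$. Applying~\eqref{eq:rate}, with that pick weighted by $t$, gives
$\E\tau_z=\E\int_0^{\tau_z}t\,(\kappa_t+\eta_t(z)+\gamma_t(z))\,dt$. Summing over $z$,
\[
\mu_1=\E\int_0^\tau\Bigl(t\kappa_t\beta_t+t\sum_{z\in Z_t}\eta_t(z)+\sum_{z\in Z_t}t\gamma_t(z)\Bigr)dt .
\]
Now use $\kappa\beta\le\kappa^2/4+\beta^2$ and $t\gamma\le 1/2+t^2\gamma^2/2$. Together with Lemma~\ref{lem:loss}, these give
\begin{equation}\label{eq:key}
\mu_1\le\frac14\,\E\int_0^\tau t\kappa_t^2\,dt+\lambda_1+\frac{\mu_1}{2}+\lambda_2 .
\end{equation}
Let $\Theta_t=\int_0^t\kappa_s\,ds$. Since $\kappa_t$ is nonincreasing, $t\kappa_t\le\Theta_t$. Exactly one pick in $K$ occurs during the life of the token, namely at time $\tau$. So two uses of~\eqref{eq:rate} give
\[
\E\int_0^\tau t\kappa_t^2\,dt\le\E\int_0^\tau\Theta_t\kappa_t\,dt=\E\Theta_\tau=\E\int_0^\tau\kappa_t\,dt=1 .
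\]
By Lemma~\ref{lem:balance} and~\eqref{eq:key}, $\mu_3=\mu_1-\lambda_1-\lambda_2\le 1/4+\mu_1/2\le 3/4$.
\end{proof}

It is convenient to treat the updated edges together with the tokens. A \emph{trigger} is either a token or one of the $2b$ ordered pairs $(x,y)$ with $xy\in B$. A trigger of the second kind is live while $x\in R$ and $y\in C$.

\begin{corollary}\label{cor:triggers}
The expected number of triggers is at most $26b$. Each ordered pair carries at most one live trigger at a time. If $y$ becomes undecided when $x$ is picked, then $(x,y)$ carried a live trigger just before that pick.
\end{corollary}
\begin{proof}
Lemma~\ref{lem:decay} applies to every token, whatever the state at its creation. Hence $\mu_{j+3}\le\frac34\mu_j$ for all $j$. Also $\mu_0,\mu_1,\mu_2\le1$, so $\sum_j\mu_j\le12$. By Lemma~\ref{lem:roots} there are at most $24b$ tokens in expectation. The other claims follow from the same lemma and the definition of the process.
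\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:influence}]
Charge each touched vertex $y$ to the trigger $(x,y)$ through which it became undecided. By~\eqref{eq:rate}, the expected total charge is the expected sum, over all triggers $(x,y)$, of the integral of $1+|N_H(y)\cap A_t|$ over the life of the trigger. This integrand is the rate at which $y$ or an alive $H$-neighbor of $y$ is picked. Any such pick ends the trigger. So the expected total charge is at most the expected number of triggers.
\end{proof}

\subsection{Connecting influence analysis to R-LFMIS}

The rules of the process give the following description of $S$.
\begin{quote}
$(\ast)$ A vertex is outside $I\cup S$ if and only if it has an earlier $H$-neighbor in $I$. A vertex of $I\cup S$ is in $S$ if and only if it has an earlier $B$-neighbor or an earlier $H$-neighbor in $S$.
\end{quote}

\begin{lemma}\label{lem:connect}
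\begin{enumerate}
\item[(a)] $M\setminus S=M'\setminus S=I$.
\item[(b)] For every $v$, $\min(\ell(v),\ell'(v))\ge c(v)$.
\item[(c)] If $v$ is not touched, then $\ell(v)=\ell'(v)$, and the eliminator of $v$ lies in $I$ and is either $v$ or an $H$-neighbor of $v$.
\item[(d)] Every $v$ is alive just before step $\ell(v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), use induction along $\pi$. A vertex of $I$ has no earlier $B$-neighbor, and its earlier $H$-neighbors are outside $I\cup S$, hence outside $M\cup M'$. So it lies in both $M$ and $M'$. A vertex outside $I\cup S$ has an earlier $H$-neighbor in $I$, so it lies in neither.

For (b), note that before step $c(v)$ neither $v$ nor a $B$-neighbor of $v$ is picked. Every $H$-neighbor picked before then is outside $I\cup S$, and hence outside $M\cup M'$.

For (c), an untouched vertex $v$ leaves $A$ and $C$ at the same step. The vertex picked at that step is clean, and is $v$ or an $H$-neighbor of $v$. By (a) and (b), it is the eliminator of $v$ in both graphs.

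For (d), $v$ leaves $A$ only when $v$ is picked or an $H$-neighbor in $I\subseteq M$ is picked. Neither happens before step $\ell(v)$.
\end{proof}

\section{Algorithm}\label{sec:algorithm}

\subsection{Data Structures}

Let $L=\lceil\log_2 n\rceil$. We partition the positions $1,\dots,n$ from left to right into \emph{windows}. The window that starts at position $s$ has length
\[
\max\{1,\lfloor\min(s,n-s)/L\rfloor\}.
\]
This length is at least $\min(s,n-s)/(2L)$, so there are $O(L\log n)=O(\log^2 n)$ windows. Let $\win(i)$ be the index of the window containing position $i$, and let $s(i)$ be the first position of that window. These values are tabulated at the start, along with $\pi$ and its inverse.

Each vertex $v$ stores $\ell(v)$ and has one bag, or \emph{bucket}, per window. An edge $vw$ is stored at both endpoints, in the bucket with index $\win(\min(\ell(v),\ell(w)))$. The record of the edge points to both copies. The marked vertices are kept in one more bag.

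For $i\le\ell(v)$, the operation $\scan(v,i)$ lists the buckets of $v$ with index at least $\win(i)$. It therefore returns exactly the stored edges $vw$ with $\ell(w)\ge s(i)$. With a two-level bitmap of the nonempty buckets, a scan that returns $k$ edges takes $O(1+k)$ work and $O(\log n)$ depth. Inserting, deleting or moving $k$ edges takes $O(k)$ expected work and $O(\log n)$ depth whp. Appendix~\ref{app:bitmap} gives the details.

\subsection{Algorithm}

Figure~\ref{fig:alg} gives the update procedure. Phase~1 finds the influence set using only the old MIS. It follows the closure rule of CHK: a marked vertex is influenced once \emph{some} earlier neighbor is, and an unmarked vertex is influenced once \emph{all} of its earlier marked neighbors are. Phase~2 solves a static problem on this set, and Phase~3 repairs the data structure.

To \emph{open} a vertex $v$ means to compute $F(v)=\scan(v,\ell(v))$. We write $F$ for the union of these lists. The words ``marked'' and ``eliminator'', and the values $\ell$, always refer to the old graph.

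\begin{figure}[ht]
\hrule\smallskip
\small
\noindent{\bf Phase 1: find the influence set.} Remove $E_-$ from the buckets. Set $\hat S\gets\emptyset$. Let $P$ be the set of marked vertices that are the later endpoint of an edge in $B$. Let $X$ be the set of unmarked vertices whose edge to their eliminator is in $E_-$. Run the following round, and repeat it while $P\ne\emptyset$.
\begin{enumerate}\itemsep0pt
\item Add $P$ to $\hat S$. For each $p\in P$, open $p$ and decrement $\mathrm{count}(v)$ for every $v\in\mathrm{wait}(p)$.
\item For each $p\in P$, add to $X$ every $v$ with $pv\in F(p)$ and $\ell(v)=\pi(p)$.
\item Open each $v\in X$. For every $vp\in F(v)$ with $p\in M\setminus\hat S$ and $\pi(p)<\pi(v)$, add $v$ to $\mathrm{wait}(p)$. Set $\mathrm{count}(v)$ to the number of such $p$.
\item Let $Q$ be the set of vertices whose count was set or lowered to zero in this round. Add $Q$ to $\hat S$.
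\item Set $P\gets\{p\in M\setminus\hat S:\ qp\in F(q)\text{ for some }q\in Q\text{ with }\pi(q)<\pi(p)\}$ and $X\gets\emptyset$.
\end{enumerate}

\noindent{\bf Phase 2: recompute the MIS.} Let $S'$ be the set of vertices in $\hat S$ that are not joined by an edge of $E_+$ to an earlier vertex of $M\setminus\hat S$. Run the parallel greedy algorithm on the vertex set $S'$, using the edges of $F\cup E_+$ inside $S'$. The new MIS $M'$ is the result together with $M\setminus\hat S$.

\medskip
\noindent{\bf Phase 3: repair the buckets.}
\begin{enumerate}\itemsep0pt
\item For each $v$ that was opened or is an endpoint of an edge in $F\cup E_+$, let $\ell'(v)$ be the least of the following candidates: $\ell(v)$, if $v$ was not opened; $\pi(v)$, if $v\in M'$; and $\pi(w)$, for each $vw\in F\cup E_+$ with $w\in M'$. All other vertices keep their elimination times.
\item For each $v$ with $\ell'(v)\ne\ell(v)$, call $\scan(v,\min(\ell(v),\ell'(v)))$. Then move all returned edges to the buckets given by $\ell'$, and insert $E_+$.
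\item Store the new elimination times, update the bag of marked vertices, and clear the temporary fields that were used.
\end{enumerate}
\hrule
\caption{Processing a batch. Each numbered step is carried out in parallel, and finishes before the next begins. The bags $\mathrm{wait}(p)$ start empty.}
\label{fig:alg}
\end{figure}

\subsection{Correctness}

Assume that the data structure is correct for $G$. After $E_-$ is removed, the buckets hold exactly the edges of $H$. We will use the following property repeatedly:
\begin{quote}
$(\dagger)$ If $v$ is opened, then $F(v)$ contains every edge $vw\in H$ with $\ell(w)\ge\ell(v)$.
\end{quote}
In particular, $F(v)$ contains the $H$-edges from $v$ to all marked vertices and to all vertices that $v$ eliminates. Also, $F$ contains every $H$-edge whose endpoints are both opened.

Let $\rho(v)$ be the round in which $v$ is added to $\hat S$.

\begin{lemma}\label{lem:phase1}
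Phase~1 ends with $\hat S=S$, and every vertex of $S$ is opened. A vertex is opened if and only if its eliminator is in $S$ or its edge to its eliminator is in $E_-$, and no vertex is opened twice. Moreover:
\begin{enumerate}
\item[(a)] If $q\in S$ is unmarked, then all of its earlier marked $H$-neighbors are in $S$. The round $\rho(q)$ is the largest of their rounds, or $1$ if there are none.
\item[(b)] If $p\in S$ is marked and has an earlier $B$-neighbor, then $\rho(p)=1$. If it has none, then $\rho(p)=1+\min_q\rho(q)$, where $q$ ranges over the earlier $H$-neighbors of $p$ in $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
A marked vertex is opened when it joins $\hat S$. An unmarked vertex is opened in round $1$ if its edge to its eliminator was deleted. Otherwise, by $(\dagger)$, it is opened exactly when its eliminator joins $\hat S$. So no vertex is opened twice. By $(\dagger)$ again, the count of an opened unmarked vertex equals its number of earlier marked $H$-neighbors outside $\hat S$.

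We show that $\hat S\subseteq S$ by induction on the order of insertion. An inserted marked vertex lies in $I\cup S$ by Lemma~\ref{lem:connect}(a). It has an earlier $B$-neighbor or an earlier $H$-neighbor in $S$, so it is in $S$ by $(\ast)$. An inserted unmarked vertex has all of its earlier marked $H$-neighbors in $S$, and so it has no earlier $H$-neighbor in $I$. By $(\ast)$ it lies in $I\cup S$. Since it is unmarked, it lies in $S$.

We show that $S\subseteq\hat S$, together with (a) and (b), by induction along $\pi$. Let $q\in S$ be unmarked. None of its earlier marked $H$-neighbors is in $I$, so all of them are in $S$ and are eventually inserted. The eliminator of $q$ is either one of them or is joined to $q$ by a deleted edge. So $q$ is opened, and its count reaches zero in the round stated in (a).

Now let $p\in S$ be marked. If it has an earlier $B$-neighbor, it is inserted in round $1$. Otherwise, by $(\ast)$, it has an earlier $H$-neighbor in $S$. Every such neighbor $q$ is unmarked and has $qp\in F(q)$. So $p$ is inserted in the round stated in (b).
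\end{proof}

\begin{lemma}\label{lem:phase2}
Phase~2 runs the parallel greedy algorithm on $G'[S']$ and computes $M'$ correctly. For each $v\in S'$, the earliest vertex of $M'$ among $v$ and its $G'$-neighbors lies in $S'$.
\end{lemma}
\begin{proof}
All vertices of $S$ are opened, so $F\cup E_+$ contains every edge of $G'[S]$. By Lemma~\ref{lem:connect}(a), $M'\setminus S=M\setminus S=I$. A vertex of $S\setminus S'$ has an earlier $G'$-neighbor in $I$, so it is not in $M'$. A vertex of $S'$ has no earlier $G'$-neighbor in $I$, by $(\ast)$ and the definition of $S'$. Hence all of its earlier neighbors in $M'$ lie in $S'$. This gives the last claim. By induction along $\pi$, it also shows that $M'\cap S'$ is the LFMIS of $G'[S']$.
\end{proof}

\begin{lemma}\label{lem:phase3}
Phase~3 computes $\ell'$ correctly and leaves every edge of $G'$ in the correct buckets.
\end{lemma}
\begin{proof}
If $v$ is not opened, then by Lemma~\ref{lem:phase1} its eliminator is in $I\subseteq M'$, and is still equal or adjacent to $v$. Hence every candidate for $v$ is the position of a vertex of $M'$ that is equal or adjacent to $v$ in $G'$.

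Let $w$ be the earliest such vertex. We check that $\pi(w)$ is a candidate, or is the value that $v$ keeps. If $w=v$, then either $v$ is opened and $\pi(v)$ is a candidate, or $v\in I$ and $\ell(v)=\pi(v)$. If $vw\in E_+$, then $\pi(w)$ is a candidate. There remain two cases with $vw\in H$.
\begin{itemize}
\item Suppose that $v$ is opened. Then $w$ is either in $S$, and so opened, or in $I$, and so marked. Either way $vw\in F$.
\item Suppose that $v$ is not opened. If $\pi(w)=\ell(v)$ we are done. Otherwise $\pi(w)<\ell(v)$, so $w\in M'\setminus M\subseteq S$. Then $w$ is opened and $\ell(w)\le\pi(w)<\ell(v)$, so $vw\in F(w)$.
\end{itemize}

Finally, consider an $H$-edge whose bucket changes. The smallest of the four old and new elimination times of its endpoints is attained at some endpoint $v$. If $\ell(v)=\ell'(v)$, the bucket would not change. So $v$ is scanned from this smallest time, and the scan returns the edge.
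\end{proof}

\section{Efficiency}\label{sec:efficiency}

\subsection{Windows}

A scan starts at the beginning of a window, so it can return neighbors that are no longer alive. We first show that this rounding does not spoil Theorem~\ref{thm:influence}.

\begin{lemma}\label{lem:windows}
$\displaystyle \E\sum_{y\text{ touched}}\bigl(1+d_{s(c(y))}(y)\bigr)=O(b)$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:influence}, it suffices to bound the expected sum of $d_{s(c(y))}(y)-d_{c(y)}(y)$ over touched $y$. We work with steps rather than continuous time. Suppose that a trigger $(x,y)$ is live just before step $i$. Then $i\le c(y)$, and $x$ is picked at step $i$ with conditional probability $1/(n-i+1)$. By Corollary~\ref{cor:triggers}, the expectation in question is at most
\begin{equation}\label{eq:extra}
\E\sum_{\text{triggers }(x,y)}\ \sum_{i:\text{ live before step }i}\frac{d_{s(i)}(y)-d_i(y)}{n-i+1}.
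\end{equation}

Consider a window that starts at $s$ and has length $k\ge2$. Then $k\le\min(s,n-s)/L\le(n-s)/2$. So the sum of $1/(n-i+1)$ over the window is at most
\[
\frac{2k}{n-s}\le\frac{2\min(s,n-s)}{L(n-s)}\le\frac{4s}{Ln}.
\]
An $H$-neighbor of $y$ that leaves $A$ at step $j$ contributes to $d_{s(i)}(y)-d_i(y)$ only if $s(i)\le j<i$. For $i\le c(y)$, this requires that $j<c(y)$ and that $i$ and $j$ share a window of length at least $2$. The total contribution of this neighbor is therefore at most $4j/(Ln)$. It is also counted in each of $d_1(y),\dots,d_j(y)$. Summing over the neighbors of $y$ gives
\begin{equation}\label{eq:hazard}
\sum_{i\le c(y)}\frac{d_{s(i)}(y)-d_i(y)}{n-i+1}\le\frac{4\Lambda(y)}{L},
\qquad\text{where}\quad \Lambda(y)=\sum_{i\le c(y)}\frac{d_i(y)}{n}.
\end{equation}

Let $h_i=d_i(y)/n\le1$. If $y$ is clean before step $i$, it leaves $C$ at that step with conditional probability at least $h_i$. Since $e^h(1-h)\le1$, the sequence $\mathbf 1[c(y)>k]\exp(\sum_{i\le k}h_i)$, for $k\ge0$, is a nonnegative supermartingale that starts at $1$. By the maximal inequality, it ever exceeds $n^4$ with probability at most $n^{-4}$. So with probability at least $1-n^{-3}$, every $y$ has $\Lambda(y)\le1+4\ln n$.

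On that event, \eqref{eq:hazard} shows that each trigger contributes $O(1)$ to~\eqref{eq:extra}, and there are at most $26b$ triggers in expectation. Off that event, we use that $\Lambda(y)\le n$ and that at most $n$ triggers into $y$ are live at once. The whole sum is then at most $4n^3$, which adds $O(1)$ to the expectation.
\end{proof}

\subsection{Depth}

One kind of path controls the number of rounds in both Phase~1 and Phase~2.

\begin{definition}
A \emph{$k$-chain} is a path $q_1,p_1,\dots,q_k,p_k$ in $H$, with increasing ranks, such that
\begin{enumerate}
\item[(i)] for $j\le k$, the vertex $p_j$ is clean just before $q_j$ is picked;
\item[(ii)] for $j<k$, the vertex $q_{j+1}$ is alive just before $p_j$ is picked; and
\item[(iii)] for $j<k$, the vertices $p_j$ and $p_{j+1}$ are not adjacent in $H$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:chain}
For any disjoint edge sets $H$ and $B$ and any $k\ge2$, a $k$-chain exists with probability at most $n^{5/2}(3/4)^{(k-2)/2}$.
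\end{lemma}
\begin{proof}
We use a second branching process, whose particles we call \emph{probes}. A probe sits on an ordered pair $(x,y)$ with $xy\in H$, and has one of two types. Each type has its own set $Z$ of successors.
\begin{itemize}
\item A $C$-probe is live while $x\in R$ and $y\in C$. It has $Z=(N_H(y)\cap A)\setminus\{x\}$.
\item An $A$-probe is live while $x\in R$ and $y\in A$. It has $Z=(N_H(y)\cap C)\setminus(N_H(x)\cup\{x\})$.
\end{itemize}
Generation $0$ consists of one $C$-probe on every such pair. If $x$ is picked while a probe on $(x,y)$ is live, the probe creates a child of the other type on $(y,z)$ for each $z$ that was in $Z$ just before the pick. We regard $Z$ as empty whenever a probe is not live. Thus $Z$ only shrinks. The \emph{weight} of a probe is the value of $\sqrt{|Z|}$ at its creation.

By (i)--(iii), a $k$-chain produces a line of descent through probes on $(q_1,p_1)$, $(p_1,q_2)$, \dots, $(q_k,p_k)$. The probe on $(q_{k-1},p_{k-1})$ is in generation $2k-4$ and has a child, so its weight is at least $1$. Generation $0$ has total weight at most $n^{5/2}$. By Markov's inequality, the lemma follows from this claim: the expected total weight of the children of a probe is at most its own weight for an $A$-probe, and at most $\sqrt{3/4}$ times its own weight for a $C$-probe.

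Fix a probe on $(x,y)$ and restart the clock at its creation. We may assume that $\beta:=|Z_0|>0$. For $z\in Z_t$, define
\[
\Gamma_t(z)=\begin{cases}
(N_H(z)\cap C_t)\setminus(N_H(y)\cup\{y\}) & \text{for a $C$-probe},\\
N_H(z)\cap A_t & \text{for an $A$-probe}.
\end{cases}
\]
A child created on $(y,z)$ at time $t$ has weight at most $\sqrt{|\Gamma_t(z)|}$. Let
\[
f(t)=\E|Z_t|,\qquad g(t)=\E\sum_{z\in Z_t}|\Gamma_t(z)| .
\]
By~\eqref{eq:rate} and the Cauchy--Schwarz inequality, the expected total weight of the children is at most $J=\int_0^\infty\sqrt{fg}\,dt$.

For both types, a pick in $Z_t$ ends the probe, so $\int f\le1$ by~\eqref{eq:rate}. For both types, a pick in $\Gamma_t(z)$ removes $z$ from $Z$, so $-f'\ge g$ and $\int g\le\beta$. Hence $J^2\le\int f\int g\le\beta$. This proves the claim for $A$-probes.

For a $C$-probe, every set $\Gamma_t(z)$ is disjoint from $Z_t$. Each of the $|Z_t|$ possible picks in $Z_t$ lowers $|Z|$ by $|Z_t|$, so we get the stronger inequality
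\[
-f'\ge g+\E|Z_t|^2\ge g+f^2 .
\]
Let $\phi=f/\beta\in[0,1]$ and $a=\int f\phi$. Then $\int f(1+\phi)\le1+a$, and
\[
\int\frac{g}{1+\phi}\le\beta\int\frac{-\phi'}{1+\phi}-\frac12\int f^2\le\beta\Bigl(\ln2-\frac a2\Bigr).
\]
By Cauchy--Schwarz and then the AM--GM inequality,
\[
J^2\le\frac\beta2(1+a)(2\ln2-a)\le\frac{\beta}{8}(1+2\ln2)^2<\frac34\beta. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:depth}
Phases~1 and~2 take $O(\log n)$ rounds whp. The depth of an update is $O(\log^2 n)$ whp.
\end{lemma}
\begin{proof}
Every round of Phase~1 after the first inserts a marked vertex. We show by induction on $k\ge1$ that a marked $p\in S$ with $\rho(p)\ge k+1$ is the end of a $k$-chain. By Lemma~\ref{lem:phase1}(b), $p$ has no earlier $B$-neighbor. It also has no earlier $H$-neighbor in $I$. So $p$ is clean until its earliest $H$-neighbor $q\in S$ is picked, and $q,p$ is a $1$-chain. The vertex $q$ is unmarked, and $\rho(q)\ge k$ by Lemma~\ref{lem:phase1}(b). If $k\ge2$, Lemma~\ref{lem:phase1}(a) gives an earlier marked $H$-neighbor $p^-\in S$ of $q$ with $\rho(p^-)\ge k$. Append $q,p$ to a $(k-1)$-chain ending at $p^-$. Condition (ii) holds because $q$ is alive until it is picked. Condition (iii) holds because $p^-$ and $p$ are both marked.

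For Phase~2, we consider the influence process with $G'$ in place of $H$ and with no updated edges. In that process $A=C$, and $v$ is alive until step $\ell'(v)$. Suppose that $p$ is selected in round $k+1$ or later of Phase~2. Then $p$ has an earlier neighbor $q\in S'\setminus M'$ that is removed in round $k$ or later. The earliest $M'$-neighbor $p^-$ of $q$ lies in $S'$ by Lemma~\ref{lem:phase2}, so it is selected in round $k$ or later. Repeating this step gives a path $q_1,p_1,\dots,q_k,p_k$ in $G'$ with increasing ranks, in which each $p_j\in M'$ and $\ell'(q_{j+1})=\pi(p_j)$. This is a $k$-chain for that process.

Lemma~\ref{lem:chain} now bounds both round counts. Each round uses a constant number of parallel batches of scans and primitives, and so does the remainder of the update. Each such batch has depth $O(\log n)$ whp.
\end{proof}

\subsection{Work}

\begin{lemma}\label{lem:work}
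The expected work of an update is $O(b)$.
\end{lemma}
\begin{proof}
A vertex $v$ is scanned at most twice: once if it is opened, and once if $\ell'(v)\ne\ell(v)$. In either case $v$ is touched, by Lemmas~\ref{lem:phase1} and~\ref{lem:connect}(c). By Lemma~\ref{lem:connect}(b), each call $\scan(v,i)$ has $i\ge c(v)$. Every edge $vw$ that it returns is therefore an $H$-edge with $\ell(w)\ge s(c(v))$. By Lemma~\ref{lem:connect}(d), there are at most $d_{s(c(v))}(v)$ such edges.

All other work is linear in $b$, the number of scans, and the number of returned edges, in expectation over the coins of the primitives. Indeed, each edge in a list $F(v)$ is examined a constant number of times in Phase~1 and causes at most one entry in a wait bag, which is read at most once. Every round after the first opens a vertex, which pays for the constant overhead of that round. Phase~2 takes linear work on a graph with at most $|S|$ vertices and $|F|+b$ edges. Phase~3 handles only opened vertices, updated edges and scanned edges.

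Thus, given $\pi$, the expected work is $O\bigl(b+\sum_{v\text{ touched}}(1+d_{s(c(v))}(v))\bigr)$. Lemma~\ref{lem:windows} completes the proof.
\end{proof}

\begin{theorem}\label{thm:main}
There is a randomized algorithm that maintains the R-LFMIS of an $n$-vertex graph, and the eliminator of every vertex, under batches of edge insertions and deletions chosen by an oblivious adversary. Its output is always correct. Every batch of $b$ updates takes $O(b)$ expected work and $O(\log^2 n)$ depth whp. Initialization on the empty graph takes $O(n\log^2 n)$ work, and the space is $O(m+n\log^2 n)$ words when the graph has at most $m$ edges.
\end{theorem}
\begin{proof}
Initially every vertex is marked and every bucket is empty. By Lemmas~\ref{lem:phase1}--\ref{lem:phase3}, the data structure is correct after each batch. Since the adversary is oblivious, the sets $H$ and $B$ of each batch are independent of $\pi$. So Lemmas~\ref{lem:depth} and~\ref{lem:work} apply to each batch separately. The space and initialization bounds come from the $O(\log^2 n)$ buckets at each vertex.
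\end{proof}

Taking $b=1$ and running the algorithm on one processor gives the following.

\begin{corollary}
Against an oblivious adversary, a maximal independent set of a fully dynamic graph can be maintained explicitly in $O(1)$ expected time per update, without amortization.
\end{corollary}

Pivot~\cite{ACN} puts two vertices in the same cluster exactly when they have the same eliminator. So Theorem~\ref{thm:main} also maintains the cluster labels of Pivot, an expected $3$-approximation for correlation clustering, within the same bounds.

\section{Conclusion}

Against an oblivious adversary, the expected work needed to maintain an MIS is $\Theta(1)$ per update, both sequentially and in parallel batches. The expectation cannot be replaced by a high probability bound for any algorithm that stores the R-LFMIS explicitly. To see this, take a star on $n-1$ vertices and join its center to the remaining vertex. With probability $1/(n(n-1))$, that vertex is first in $\pi$ and the center is second, and then every leaf enters the MIS.

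We have not shown that the depth is optimal. One batch can insert an arbitrary graph, so any improvement must also apply to static MIS with linear work. It would also be interesting to know whether the decay in Lemma~\ref{lem:decay} has an analogue for other random greedy processes, such as greedy coloring.

\begin{thebibliography}{99}\small
\bibitem{ACN} N.~Ailon, M.~Charikar, and A.~Newman. Aggregating inconsistent information: ranking and clustering. \emph{J.~ACM}, 2008.
\bibitem{ABI} N.~Alon, L.~Babai, and A.~Itai. A fast and simple randomized parallel algorithm for the maximal independent set problem. \emph{J.~Algorithms}, 1986.
\bibitem{AOSS} S.~Assadi, K.~Onak, B.~Schieber, and S.~Solomon. Fully dynamic maximal independent set with sublinear update time. \emph{STOC}, 2018.
\bibitem{BDHSS} S.~Behnezhad, M.~Derakhshan, M.~Hajiaghayi, C.~Stein, and M.~Sudan. Fully dynamic maximal independent set with polylogarithmic update time. \emph{FOCS}, 2019.
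\bibitem{BBFKS} A.~Bernstein, S.~Bhattacharya, N.~Fischer, P.~Kiss, and T.~Saranurak. Separations between oblivious and adaptive adversaries for natural dynamic graph problems. \emph{SODA}, 2026.
\bibitem{BB} G.~Blelloch and A.~Brady. Parallel batch-dynamic maximal matching with constant work per update. \emph{SPAA}, 2025.
\bibitem{Bag} G.~Blelloch, A.~Brady, L.~Dhulipala, J.~Fineman, K.~Gowda, and C.~Hutton. Faster parallel batch-dynamic algorithms for low out-degree orientation. arXiv:2602.17811, 2026.
\bibitem{BBDFL} G.~Blelloch, A.~Brady, L.~Dhulipala, J.~Fineman, and J.~Lo. Parallel batch-dynamic maximal independent set. arXiv:2604.07515, 2026.
\bibitem{BFGS} G.~Blelloch, J.~Fineman, Y.~Gu, and Y.~Sun. Optimal parallel algorithms in the binary-forking model. \emph{SPAA}, 2020.
\bibitem{BFS} G.~Blelloch, J.~Fineman, and J.~Shun. Greedy sequential maximal independent set and matching are parallel on average. \emph{SPAA}, 2012.
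\bibitem{CHK} K.~Censor-Hillel, E.~Haramaty, and Z.~Karnin. Optimal dynamic distributed MIS. \emph{PODC}, 2016.
\bibitem{CZ} S.~Chechik and T.~Zhang. Fully dynamic maximal independent set in expected poly-log update time. \emph{FOCS}, 2019.
\bibitem{CFZ} H.~Chen, S.~Fan, and T.~Zhang. Faster dynamic maximal independent set against adaptive adversaries. arXiv:2611.05932, 2026.
\bibitem{DMM24} M.~Dalirrooyfard, K.~Makarychev, and S.~Mitrovi\'c. Pruned Pivot: correlation clustering algorithm for dynamic, parallel, and local computation models. arXiv:2402.15668, 2024.
\bibitem{DMM26} M.~Dalirrooyfard, K.~Makarychev, and S.~Mitrovi\'c. A simple average-case analysis of recursive randomized greedy MIS. arXiv:2604.01462, 2026.
\bibitem{FN} M.~Fischer and A.~Noever. Tight analysis of parallel randomized greedy MIS. \emph{ACM Trans. Algorithms}, 2020.
\bibitem{GSSB} Y.~Gu, J.~Shun, Y.~Sun, and G.~Blelloch. A top-down parallel semisort. \emph{SPAA}, 2015.
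\bibitem{Luby} M.~Luby. A simple parallel algorithm for the maximal independent set problem. \emph{SIAM J.~Comput.}, 1986.
\bibitem{MS} S.~Mitrovi\'c and W.-H.~Sheu. Tight query depth of recursive randomized greedy MIS. arXiv:2611.29854, 2026.
\bibitem{Sol} S.~Solomon. Fully dynamic maximal matching in constant update time. \emph{FOCS}, 2016.
\bibitem{YYI} Y.~Yoshida, M.~Yamamoto, and H.~Ito. An improved constant-time approximation algorithm for maximum matchings. \emph{STOC}, 2009.
\end{thebibliography}

\appendix
\section{Appendix}

\subsection{Listing the nonempty buckets}\label{app:bitmap}

Each vertex keeps one bit per bucket, indicating whether that bucket is nonempty. These bits fill $O(\log n)$ words. A summary of $O(\log n)$ bits, which fills $O(1)$ words, records which of those words are nonzero. The lowest set bit of a word can be found in constant time from a shared table of size $O(\sqrt n)$.

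To list the nonempty buckets with index at least $j$, mask the word containing bit $j$, and use the masked summary to enumerate the later nonzero words. Then enumerate the set bits of all these words, with the words handled in parallel. Each enumeration has $O(\log n)$ steps, and all but $O(1)$ of the words examined yield a nonempty bucket. Listing and flattening the buckets completes a scan in the stated bounds.

To update $k$ edges, semisort the changes by vertex and bucket, and update the bags in parallel. Next, group the affected buckets by bitmap word, and update the $O(\log n)$ bits of each word sequentially. Finally, update the summaries in the same way. This takes $O(k)$ expected work and $O(\log n)$ depth whp.

\subsection{Edges given by their endpoints}\label{app:hash}

If deletions name only the endpoints of an edge, we look up its record in a chained hash table. Suppose the table has as many slots as an upper bound on the number of edges. We process a batch by semisorting it by slot and handling each slot sequentially. With a random hash function, this takes $O(b)$ expected work and $O(\log n)$ depth whp, so Theorem~\ref{thm:main} is unaffected. If no upper bound is known, the table can be resized by doubling, and only the cost of this resizing is amortized.

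\end{document}
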